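\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\Si}{\mathfrak{S}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Superfunctors and admissible representations]{Polynomial superfunctors and admissible representations of infinite symmetric groups}
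\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible admissible representations of the pairs $(G,K)$ of Olshanski and Neretin, in which $G$ is a product of infinite symmetric groups and $K$ permutes infinitely many finite cells. The basic example is $G=\Si_\infty^d$ with $K$ the diagonal. A representation is determined by a vector in the symmetric algebra of a polynomial superfunctor, an irreducible representation of its compact stabilizer, and a tuple of partitions. In particular, all these pairs are of type I. The classification also covers Sergeev superalgebras and wreath products.
\end{abstract}

\maketitle

\section{Introduction}

Admissible representations of infinite symmetric groups go back to Olshanski \cite{Ol}, who used them to extend Thoma's description \cite{Th} of the characters of $\Si_\infty$ to a full representation theory. We begin with the basic example.

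Let $\Si_\infty$ be the group of finitary permutations of $\{1,2,\dots\}$. Put $G=\Si_\infty^d$, let $K$ be the diagonal subgroup, and let $K_n\subset K$ be the subgroup fixing $1,\dots,n$. A unitary representation of $G$ is \emph{admissible} if the vectors fixed by some $K_n$ are dense. It is \emph{spherical} if it has a nonzero $K$-fixed vector.

For $d=1$, the irreducible admissible representations were found by Lieberman \cite{Li}. For $d=2$, the spherical ones correspond to Thoma's characters. Olshanski proved that this pair is of type I, and Okounkov \cite{Ok} completed the classification of its admissible representations. Their results also cover two pairs in which $K$ is the hyperoctahedral group. The case of a Young subgroup $K$ is due to Nessonov \cite{Nes}. Analogues of Thoma's theorem are known for spin characters \cite{Na} and for wreath products \cite{HH}.

Neretin \cite{Ne1,Ne2} extended the theory to $d\ge3$ and to a large family of similar pairs. He showed that their admissible representations are governed by categories of surfaces and graphs. He also attached a spherical representation to each even unit vector in a tensor product $V_1\otimes\dots\otimes V_d$ of Hilbert superspaces. As far as we know, the classification problem for these pairs has remained open, even for the spherical representations of $\Si_\infty^3$. One difficulty is that the parameters now include tensors of order three, which have no normal form.

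Our purpose is to solve this problem for the whole family. For $d=3$, we show that the irreducible spherical representations correspond to the even unit vectors
\begin{equation}\label{eq:three}
\begin{split}
\xi\in{}&(\Hc_1\otimes\Hc_2\otimes\Hc_3)\oplus(\Hc_{12}\otimes\Hc_3)\\
&\oplus(\Hc_{13}\otimes\Hc_2)\oplus(\Hc_{23}\otimes\Hc_1)\oplus\Hc_{123},
\end{split}
\end{equation}
up to unitary equivalence, where the seven Hilbert superspaces are taken as small as possible. The first summand gives Neretin's tensor products, and the others generalize Thoma's parameter $\gamma$. A general irreducible admissible representation is given by such a vector, an irreducible representation of its stabilizer, and three partitions, subject to one condition on degrees.

Our setting resembles the approach of Axtell \cite{Ax} to Schur superalgebras. There, modules are replaced by even linear functors on a category built from the wreath products $\B\wr\Si_n$, with $\B$ the ground field or a Clifford superalgebra, and a functor is recovered from its value at one object. We enlarge the category of wreath products by adjoining the $K$-fixed vector. Superspaces are then forced on us, even when $\B=\CC$, and (\ref{eq:three}) appears as a component of the symmetric algebra of a polynomial superfunctor. As in \cite{Ax}, the ordinary and spin cases are treated together.

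Section \ref{sec:prelim} defines the pairs and the parameters. In Section \ref{sec:diag} we identify admissible representations with functors on a category of diagrams. Section \ref{sec:main} contains the classification, Theorem \ref{thm:main}, and a duality with Schur superalgebras. In Section \ref{sec:ex} we return to $\Si_\infty^d$ and show that Neretin's spherical functions are dense among all of them. The facts about tensor categories that we need are collected in Appendix \ref{app}.

Several ingredients come from earlier work. Our category of diagrams is a monoidal form of the categories of double cosets in \cite{Ol,Ne2}, and Proposition \ref{prop:equiv} is a version of the multiplicativity theorem proved there. The operator $A$ in Proposition \ref{prop:compact} is modelled on the operators used in \cite{Ol,Ok} and on the statistics parameter of \cite{DHR}. The superspaces come from the theorem of Doplicher and Roberts \cite{DR}, which is the only substantial result that we quote. The principle that superspaces supply the missing points of a twisted commutative algebra appears in Snowden's work \cite{Sn}.

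\section{Superalgebras and admissible representations}\label{sec:prelim}

\subsection{Preliminaries}
A \emph{Hilbert superspace} is a complex Hilbert space with an orthogonal $\Z_2$-grading. Tensor products follow the sign rule, adjoints are the ordinary ones, and $\Pi$ denotes the parity change.

A \emph{supercategory} is a category enriched over complex superspaces. A \emph{representation} of a supercategory with an involution $*$, and in particular of a $*$-superalgebra, is an even linear $*$-functor to Hilbert superspaces and bounded operators. Subrepresentations are closed and graded. Intertwiners are even and uniformly bounded. A representation is \emph{primary} if the centre of its algebra of intertwiners is $\CC$.

\subsection{Wreath products}
Fix \emph{colours} $1,\dots,d$ and finite dimensional $C^*$-superalgebras $\B_1,\dots,\B_d$. A \emph{coloured set} is a set $S$ with a map $b:S\to\{1,\dots,d\}$. If $S$ is finite, its \emph{content} $c(S)\in\N^d$ counts the points of each colour, and we put $\B_S=\bigotimes_{s\in S}\B_{b(s)}$.

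Let $\W$ be the supercategory of finite coloured sets with
\[
\W(S,S')=\bigoplus_{\sigma}\ \sigma\,\B_S ,
\]
where $\sigma$ runs over the colour preserving bijections $S\to S'$. The composition and involution are those of a wreath product, so that
\[
\W(S):=\W(S,S)\cong\bigotimes_b\ \B_b\wr\Si_{c(S)_b}.
\]
Disjoint union makes $\W$ symmetric monoidal. For an infinite coloured set $\Omega$, let $\W(\Omega)$ be the union of the algebras $\W(S)$ over the finite subsets $S\subset\Omega$.

\subsection{Admissible representations}
Fix nonempty finite coloured sets $D_1,\dots,D_q$, even projections $e_i\in\W(D_i)$, and a finite coloured set $F$. Put
\[
\Omega=F\sqcup\bigsqcup_{i=1}^q D_i\times\{1,2,\dots\},\qquad \A=\W(\Omega).
\]
The subsets $D_i\times\{m\}$ are the \emph{cells} of type $i$. Each cell $\beta$ of type $i$ carries a copy $e_\beta\in\A$ of $e_i$. The finitary permutations of the cells which preserve types form a group of even unitaries in $\A$.

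Let $H$ be a representation of $\A$ and $I$ a finite set of cells. Let $H_I$ be the space of vectors fixed by all $e_\beta$ with $\beta\notin I$, and by all permutations of the cells outside $I$. We call $H$ \emph{admissible} if $\bigcup_IH_I$ is dense, and \emph{spherical} if $H_\emptyset\neq0$.

\begin{examples}\label{ex:pairs}
(i) Let all $\B_b=\CC$, and let $e_i$ be the average over a group $\Gamma_i$ of colour preserving permutations of $D_i$. Then $\A$ is the group algebra of a product $G$ of symmetric groups. We obtain the admissible representations of the pair $(G,K)$ with $K=\prod_i\Gamma_i\wr\Si_\infty$, as in \cite{Ol,Ne2}. Here $\A$ is even, so an irreducible representation is purely even or purely odd, and the grading can be ignored.

(ii) If $\B_b$ is the group algebra of a finite group, the corresponding factor of $G$ becomes a wreath product. If $\B_b$ is the Clifford superalgebra $\C(1)$ on one odd self-adjoint unitary, the corresponding factor of $\A$ is a Sergeev superalgebra.
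\end{examples}

\begin{lemma}\label{lem:square}
The orthogonal projections $P_I$ onto the spaces $H_I$ satisfy $P_IP_J=P_{I\cap J}$.
\end{lemma}

\begin{proof}
Let $v\in H_J$ and $w\in H_I$. Let $Q_N$ be the average over the permutations $\kappa$ of those cells $D_i\times\{m\}$ with $m\le N$ which lie outside $I\cap J$. The projections $Q_N$ decrease to a projection $Q$.

If $\kappa(J\setminus I)$ is disjoint from $I$, then $\kappa$ agrees on $J$ with a permutation fixing each cell of $I$. Hence $\la\kappa v,w\ra=\la v,w\ra$. Also, for $\beta\notin I\cap J$ we have $e_\beta\kappa v=\kappa v$ whenever $\kappa^{-1}\beta\notin J$. Each of these conditions holds for a proportion of the $\kappa$ which tends to $1$. Therefore $\la Qv,w\ra=\la v,w\ra$ and $Qv\in H_{I\cap J}$. Thus $P_Iv=Qv\in H_{I\cap J}$.
\end{proof}

\subsection{Polynomial superfunctors}
By a \emph{polynomial superfunctor} we mean a representation $S\mapsto\Hc[S]$ of $\W$. For one colour and $\B_1=\CC$ or $\C(1)$, these are Hilbert space versions of the functors of types I and II in \cite{Ax}, written in terms of their $\W(S)$-supermodules by Schur--Weyl--Sergeev duality.

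If $\Hc[\emptyset]=0$, the \emph{symmetric algebra} of $\Hc$ is the polynomial superfunctor
\[
\Sym(\Hc)[S]=\bigoplus_{\pi}\ \bigotimes_{C\in\pi}\Hc[C].
\]
The sum is orthogonal and runs over the set partitions $\pi$ of $S$. Different orderings of the blocks are identified by the sign rule. Juxtaposition gives associative and supercommutative products
\[
\Sym(\Hc)[S]\otimes\Sym(\Hc)[S']\to\Sym(\Hc)[S\sqcup S'].
\]
They are isometries. The image is the sum over those $\pi$ for which $S$ is a union of blocks.

\begin{definition}\label{def:datum}
A \emph{datum} $\xi$ consists of a polynomial superfunctor $\Hc$ with $\Hc[\emptyset]=0$, together with even unit vectors
\[
\xi_i\in\Sym(\Hc)[D_i],\qquad e_i\xi_i=\xi_i\qquad(1\le i\le q).
\]
It is \emph{minimal} if there is no proper subrepresentation $\Hc_1\subset\Hc$ with all $\xi_i$ in $\Sym(\Hc_1)$. An \emph{equivalence} of data is a unitary intertwiner $\Hc\to\Hc'$ which carries each line $\CC\xi_i$ to $\CC\xi_i'$. Let $U_\xi$ be the group of self-equivalences of $\xi$.
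\end{definition}

An element $t$ of the torus $U(1)^d$ acts on $\Hc[C]$ by $t^{c(C)}$. This gives a central homomorphism $U(1)^d\to U_\xi$. An irreducible representation $\tau$ of $U_\xi$ therefore has a \emph{degree} $\deg\tau\in\Z^d$, defined by $\tau(t)=t^{\deg\tau}$.

\section{Categories of diagrams}\label{sec:diag}

\subsection{The category $\D$}
The objects of $\D$ are the pairs $(S,n)$, with $S$ a finite coloured set and $n\in\Z^q$. We put $(S,n)\otimes(S',n')=(S\sqcup S',n+n')$ and write
\[
X_S=(S,0),\qquad L^n=(\emptyset,n),\qquad \one=(\emptyset,0).
\]
Let $\varepsilon_1,\dots,\varepsilon_q$ be the standard basis of $\Z^q$. As a symmetric monoidal $*$-supercategory, $\D$ is generated by the morphisms of $\W$, acting on the first entry, and by even morphisms $a_i:\one\to(D_i,\varepsilon_i)$. The relations are those of $\W$, including its tensor product and symmetry, together with
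\[
a_i^*a_i=1,\qquad e_ia_i=a_i .
\]
All morphisms preserve the \emph{degree} $\deg(S,n)=c(S)-\sum_i n_i\,c(D_i)$.

Representations of $\D$ are not required to be monoidal. Such a representation $M$ thus consists of representations $M(-,n)$ of $\W$ and even operators $a_i:M(S,n)\to M(D_i\sqcup S,n+\varepsilon_i)$ with the following properties, which express the relations and the interchange law.
\begin{itemize}
\item[(R1)] Each $a_i$ is an isometry, satisfies $e_ia_i=a_i$, and commutes with the morphisms of $\W$ acting on the other points.
\item[(R2)] Operators $a_i$ and $a_j$ acting on disjoint sets of points commute. So do $a_i$ and $a_j^*$.
\end{itemize}

For $m\in\N^q$, let $D^m$ be the disjoint union of $m_i$ copies of each $D_i$. Let $a^m:\one\to(D^m,m)$ be the corresponding product of the $a_i$. A \emph{diagram} from $(S,n)$ to $(S',n')$ is a morphism
\begin{equation}\label{eq:diagram}
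\big((a^{m'})^*\otimes1\big)\circ\sigma x\circ(a^m\otimes1),
\end{equation}
where $n+m=n'+m'$, the map $\sigma:D^m\sqcup S\to D^{m'}\sqcup S'$ is a colour preserving bijection, and $x$ is a tensor product of homogeneous elements. A \emph{through strand} is a point $s\in S$ with $\sigma(s)\in S'$.

By (R2), a composite of two diagrams is again a diagram up to sign, and its through strands are the composites of through strands. In particular, diagrams span the morphisms of $\D$. The diagram (\ref{eq:diagram}) has norm at most $\|x\|$ in every representation.

\subsection{Representations as functors}

\begin{proposition}\label{prop:equiv}
The category of admissible representations of $\A$ is equivalent to the category of representations $M$ of $\D$ which vanish outside degree $c(F)$. Under this equivalence $H_\emptyset=M(X_F)$.
\end{proposition}

\begin{proof}
Let $\Omega(S)$ be the union of $S$ and all the cells. For objects $(S,n)$ and $(S',n')$ of degree $c(F)$, consider the colour preserving bijections $\Omega(S)\to\Omega(S')$ which map almost every cell $D_i\times\{m\}$ identically onto $D_i\times\{m+n_i-n_i'\}$. Such bijections exist because the degrees agree. Together with the algebras $\B_T$, for finite subsets $T$, they span a supercategory in which all objects are unitarily isomorphic and $\End(F,0)=\A$. A representation $H$ of $\A$ therefore extends to a representation $(S,n)\mapsto H(S,n)$ of this supercategory.

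Put $M(S,n)=H(S,n)_\emptyset$. Moving the first cell $\beta$ of type $i$ into the finite part identifies $M(D_i\sqcup S,n+\varepsilon_i)$ with $H(S,n)_{\{\beta\}}$. Let $a_i$ be the inclusion of $H(S,n)_\emptyset$ in this space. Then (R1) and the first half of (R2) are immediate. The second half of (R2) is the equality $P_{\{\beta\}}P_{\{\beta'\}}=P_\emptyset$ of Lemma \ref{lem:square}, for distinct cells $\beta$ and $\beta'$.

Conversely, suppose $M$ is given. For a finite set $I$ of cells, let $Y_I=(F\sqcup\bigcup I,n)$, where $n_i$ counts the cells of type $i$ in $I$. The $a_i$ give compatible isometries $a:M(Y_I)\to M(Y_J)$ for $I\subset J$. The completed union $H$ is a representation of $\A$, and $M(Y_I)\subset H_I$. So $H$ is admissible.

Let $v,w\in M(Y_J)$, and let $\kappa$ fix the cells of $I$ and move those of $J\setminus I$ outside $J$. Then (R2) gives $\la\kappa v,w\ra=\la a^*v,a^*w\ra$. Averaging over $\kappa$ as in Lemma \ref{lem:square} shows that $H_I=M(Y_I)$.

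Finally, every object of degree $c(F)$ embeds isometrically in some $Y_I$. The morphisms between the $Y_I$ are spanned by diagrams (\ref{eq:diagram}) whose middle objects are again of the form $Y_J$. Hence the two constructions are inverse to each other.
\end{proof}

\subsection{Fock functors}
A datum $\xi$ defines a representation $M_\xi$ of $\D$, which we call its \emph{Fock functor}. We put
\[
M_\xi(S,n)=\Sym(\Hc)[S],
\]
and let $a_i$ act as multiplication by $\xi_i$. The adjoint $a_i^*$ kills the summands in which $D_i$ is not a union of blocks, and contracts the other summands with $\xi_i$. This description gives (R1) and (R2). It also shows that the products $M_\xi(X)\otimes M_\xi(Y)\to M_\xi(X\otimes Y)$ are natural for all morphisms of $\D$.

\subsection{Central characters}
The even endomorphisms of $\one$ form a commutative $*$-algebra. For such an endomorphism $z$ and a representation $M$, the operators $M(z\otimes1)$ form an intertwiner of $M$ which commutes with all intertwiners. If these operators are scalars $\varphi(z)$, we say that $M$ has \emph{central character} $\varphi$.

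Every primary representation has a central character, and so does every irreducible one. The Fock functor $M_\xi$ has the central character $\varphi_\xi$ given by
\begin{equation}\label{eq:phi}
\varphi_\xi\big((a^m)^*w\,a^m\big)=\la w\,\xi^m,\xi^m\ra\qquad(w\in\W(D^m)\text{ even}),
\end{equation}
where $\xi^m=\prod_i\xi_i^{m_i}$.

Let $\varphi$ be the central character of a nonzero representation. Define $\|f\|$ to be the supremum of $\|M(f)\|$ over all $M$ with central character $\varphi$. If $M$ is such a representation, so is $M(-\otimes X)$. It follows that $\|f\otimes1\|\le\|f\|$ and $\|1_\one\|=1$.

We divide $\D$ by the null morphisms and complete it. We then adjoin parity shifts, finite direct sums and images of even projections. The even morphisms of the result form a symmetric tensor $C^*$-category $\C=\C_\varphi$ with $\End(\one)=\CC$. The symmetry of $\Pi\one\otimes\Pi\one$ is $-1$, and odd morphisms $X\to Y$ are recovered as morphisms $X\to\Pi Y$. Every representation of $\D$ with central character $\varphi$ extends uniquely to $\C$.

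\subsection{Diagrams without through strands}
We now use the terminology of Appendix \ref{app}. An object of $\C$ is \emph{finite} if it has a dual. A morphism is \emph{compact} if it is a norm limit of morphisms which factor through finite objects. Let $\C^f$ be the full subcategory of finite objects.

\begin{lemma}\label{lem:through}
A morphism of $\C$ between objects of $\D$ is compact if and only if it lies in the closed span of the diagrams without through strands.
\end{lemma}

\begin{proof}
Consider a diagram (\ref{eq:diagram}) without through strands. Each point of $D^m$ is sent either to $S'$ or to $D^{m'}$, and all of $S$ is sent to $D^{m'}$. So the diagram is a contraction $[\eta,\zeta]$, as in (\ref{eq:contr}), along the points which pass from $D^m$ to $D^{m'}$. Here $\eta$ is built from $a^m$ and $\zeta$ from $a^{m'}$. We absorb a suitable $L^n$ and a parity shift into the contracted object, so that $\eta$ and $\zeta$ are even morphisms from $\one$. The diagram is then compact by Proposition \ref{prop:compact}.

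Conversely, suppose $f:X\to Y$ factors through a finite object $Z$ with dual $\bar Z$. Then $f=(1_Y\otimes\zeta^*)(\eta\otimes1_X)$ for some $\eta:\one\to Y\otimes\bar Z$ and $\zeta:\one\to\bar Z\otimes X$. Embed $\bar Z$ in a sum of objects of $\D$ and their shifts, and approximate the components of $\eta$ and $\zeta$ by combinations of diagrams. The resulting diagrams from $X$ to $Y$ have no through strands.
\end{proof}

\begin{lemma}\label{lem:fock}
Let $M=M_\xi$ be a Fock functor with central character $\varphi$, and let $Z$ be a finite subobject of $(S,n)$.
\begin{itemize}
\item[(i)] If $\Hc_1\subset\Hc$ is a subrepresentation with all $\xi_i$ in $\Sym(\Hc_1)$, then $M(Z)\subset\Sym(\Hc_1)[S]$.
\item[(ii)] The product $M(Z)\otimes M(X)\to M(Z\otimes X)$ is unitary for every $X$.
\end{itemize}
Consequently $M$ restricts to a fibre functor on $\C^f$.
\end{lemma}

\begin{proof}
Let $j$ be a diagram from $(S,n)$ to itself without through strands, and apply $j\otimes1_X$ to a vector. The operator $(a^{m'})^*$ removes whole blocks or gives zero. Every point of the output set $S$ comes from $D^m$. So every remaining block which meets $S$ is a block of $\xi^m$. Such a block lies inside $S$, and it carries a vector of $\Hc_1$.

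By Lemma \ref{lem:through}, the projection onto $Z$ is a limit of combinations of such $j$. This proves (i) and (ii). Thus $M$ is a symmetric tensor $*$-functor on $\C^f$. Its values there are dualizable, hence finite dimensional.
\end{proof}

\section{The classification and Sergeev duality}\label{sec:main}

\subsection{Central characters and data}
We first determine the central characters.

\begin{theorem}\label{thm:data}
The map $\xi\mapsto\varphi_\xi$ is a bijection from the equivalence classes of minimal data to the central characters of nonzero representations of $\D$. For minimal $\xi$, the group $U_\xi$ is compact, and $M_\xi$ identifies $\C^f$ with the category of finite dimensional Hilbert superspaces carrying a continuous even unitary action of $U_\xi$.
\end{theorem}

\begin{proof}
Fix $\varphi$. Theorem \ref{thm:DR} gives a fibre functor $\omega$ on $\C^f$, with a compact automorphism group $\widehat U$. The sums of $\one$ and $\Pi\one$ form a copy of the category of finite dimensional Hilbert superspaces. By the uniqueness of fibre functors, we may identify $\omega$ with the identity on this subcategory.

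Every element of $\widehat U$ acts on $\omega(\Pi\one)$ by $\pm1$, and the parity operator acts by $-1$. So $\widehat U=U\times\Z_2$, where $U$ acts trivially on $\omega(\Pi\one)$. Hence $\C^f$ is the category of finite dimensional Hilbert superspaces with an action of $U$.

\emph{Step 1: a functor on $\C$.} For $X\in\C$, let $\Fc(X)$ be the completed union of the spaces $\omega(Z)$ over the finite subobjects $Z\subset X$. By Lemma \ref{lem:finite}(i), this union is directed and $\Fc$ is a representation of $\C$. Equivalently,
\begin{equation}\label{eq:F}
\Fc(X)=\bigoplus_{Z}\Hom(Z,X)\otimes\omega(Z),
\end{equation}
a Hilbert sum over the simple finite objects.

The tensor structure of $\omega$ gives natural isometric products $\Fc(X)\otimes\Fc(Y)\to\Fc(X\otimes Y)$, which are associative and supercommutative. By Lemma \ref{lem:finite}(ii), they are unitary if $X$ or $Y$ is finite. Each $\omega(L^{\varepsilon_i})$ is an even line, since $L^{\varepsilon_i}$ is invertible with trivial symmetry. We choose unit vectors in these lines and so identify $\Fc(S,n)$ with $\Fc(X_S)$.

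Put $\Hc[\emptyset]=0$. For $C\neq\emptyset$, let $\Hc[C]\subset\Fc(X_C)$ be the orthogonal complement of all products $\Fc(X_{C_1})\Fc(X_{C_2})$, where $C=C_1\sqcup C_2$ and both parts are nonempty. This is a polynomial superfunctor. If $p$ is the projection onto a finite subobject of $X_{C_1}$, then the range of $\Fc(p\otimes1)$ lies in $\Fc(X_{C_1})\Fc(X_{C_2})$. Therefore
\begin{equation}\label{eq:prim}
\Fc(p\otimes1)\,\Hc[C]=0 .
\end{equation}

\emph{Step 2: multiplication $\Sym(\Hc)[S]\to\Fc(X_S)$ is unitary.} It has dense range by induction on $\#S$, and it is isometric on each summand. We must show that the images of the summands for two partitions $\pi\ne\pi'$ are orthogonal. After exchanging $\pi$ and $\pi'$ if necessary, there are blocks $C\in\pi$ and $C'\in\pi'$ such that $C_1=C\cap C'$ and $C_2=C\setminus C'$ are nonempty. Put $C_3=C'\setminus C$ and $C_4=S\setminus(C\cup C')$, and write $X_k=X_{C_k}$.

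Let $f:Z\to X_1\otimes X_3$ and $f':Z'\to X_3\otimes X_4$ be inclusions of finite subobjects. It suffices to show that $\Fc(f^*\otimes1)$ kills $\Hc[C]\,\omega(Z')$. Consider
\[
t=(f^*\otimes1)(1\otimes f'):X_1\otimes Z'\to Z\otimes X_4 .
\]
By Lemma \ref{lem:through}, we may approximate $f$ and $f'$ by combinations of diagrams without through strands. The same is then true of $t$, so $t$ is compact. By Lemma \ref{lem:finite}(ii) and (iii), $t$ is a norm limit of morphisms $t(p\otimes1)$, with $p$ the projection onto a finite subobject of $X_1$. Now (\ref{eq:prim}) shows that $\Fc(t\otimes1_{X_2})$ kills $\Hc[C]\,\omega(Z')$, as required.

Put $\xi_i=\Fc(a_i)1$. By naturality of the products, $a_i$ acts on $\Fc$ as multiplication by $\xi_i$. Thus $\Fc=M_\xi$ and $\varphi=\varphi_\xi$. The spaces $\Fc(Z)$ with $Z$ finite span $\Fc$, so $\xi$ is minimal by Lemma \ref{lem:fock}(i).

\emph{Step 3: $U=U_\xi$.} The group $U$ acts on $\Fc$ by multiplicative unitary intertwiners. It therefore preserves $\Hc$ and the lines $\CC\xi_i$.

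Conversely, let $u\in U_\xi$, with $u\xi_i=\chi_i\xi_i$. Let $u$ act on $\Fc(S,n)$ by $\Sym(u)\prod_i\chi_i^{-n_i}$. This is a multiplicative intertwiner, so it restricts to an element of $U$. The two constructions are inverse. Note that $t\in U(1)^d$ acts on $\Fc(S,n)$ by $t^{\deg(S,n)}$.

\emph{Step 4: uniqueness.} Let $(\Hc',\xi')$ be a minimal datum with central character $\varphi$, and put $M'=M_{\xi'}$. By Lemma \ref{lem:fock} and Theorem \ref{thm:DR}, there is a unitary monoidal isomorphism from $\omega$ to the restriction of $M'$. After multiplying by the parity operator if necessary, it is the identity on $\Pi\one$. It extends to a multiplicative isometric intertwiner $\iota:\Fc\to M'$, with $\iota(\xi_i)\in\CC\xi'_i$. It remains to prove that $\iota(\Hc)\subset\Hc'$, for then minimality gives equality.

The space $\Hc[C]$ is stable under $\widehat U$. By (\ref{eq:F}), it is therefore spanned by subspaces $\omega(Y)$ with $Y\subset X_C$ finite. Fix such a $Y$ and a splitting $C=C_1\sqcup C_2$ into nonempty parts. Let
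\[
\eta:\one\to X_{C_1}\otimes W,\qquad W=X_{C_2}\otimes\bar Y,
\]
correspond to the inclusion of $Y$. By (\ref{eq:prim}), we have $(p\otimes1)\eta=0$ for every finite subobject of $X_{C_1}$ with projection $p$. Thus $p[\eta,\eta]=0$ for all such $p$. Since $[\eta,\eta]$ is compact, it is zero.

Let $\eta^0$ be the component of the vector $M'(\eta)1$ in $M'(X_{C_1})\otimes M'(W)$. A matrix coefficient of $M'([\eta,\eta])$ is an inner product of two vectors involving two copies of $C_1$. In one vector the first copy is a union of blocks, and in the other the second copy is. So only $\eta^0$ contributes, and $M'([\eta,\eta])$ is the contraction $[\eta^0,\eta^0]$ formed in Hilbert superspaces. Its nonzero eigenvalues are, up to sign, the squares of the Schmidt coefficients of $\eta^0$. Hence $\eta^0=0$.

By Lemma \ref{lem:fock}(ii), $M'(\eta)1=\sum_k y_k\otimes\bar y_k$ for bases $(y_k)$ of $M'(Y)$ and $(\bar y_k)$ of $M'(\bar Y)$. So $\eta^0=0$ says that $M'(Y)$ is orthogonal to $M'(X_{C_1})M'(X_{C_2})$. This holds for every splitting, and therefore $M'(Y)\subset\Hc'[C]$.
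\end{proof}

\subsection{Irreducible representations}
Fix a minimal datum $\xi$ and put $\C=\C_{\varphi_\xi}$. For each irreducible representation $\tau$ of $U_\xi$, let $Z_\tau$ be the finite object whose fibre is $\tau$, placed in even degree. It has degree $\deg\tau$ by Step 3 above. Every finite object is a sum of objects $Z_\tau$ and $\Pi Z_\tau$.

\begin{lemma}\label{lem:lowest}
Let $\#S=\#S'=k$. Every even or odd morphism $g:X_S\otimes Z_\tau\to X_{S'}\otimes Z_{\tau'}$ is a norm limit of morphisms $u+w\otimes1$ of the following form. The term $u$ is a sum of morphisms factoring through objects $X_{S''}\otimes Z$ with $\#S''<k$ and $Z$ finite. The term $w$ lies in $\W(S,S')$, and it is absent if $\tau\not\cong\tau'$.
\end{lemma}

\begin{proof}
Since $Z_\tau$ and $Z_{\tau'}$ are simple, they embed in objects $(T,n)$ and $(T',n')$ by homogeneous isometries. Let $p$ and $p'$ be the range projections, so that $g=(1\otimes p')g(1\otimes p)$. Approximate $g$ by combinations of diagrams, and approximate $p$ and $p'$ as in Lemma \ref{lem:through}. Then $g$ is a limit of combinations of diagrams whose through strands all run from $S$ to $S'$.

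After reordering points, such a diagram has the form $w\otimes j$. Here $w$ is a morphism of $\W$ on a subset $S_1\subset S$, and $j$ has no through strands. If $S_1\neq S$, then $j$ is compact, so $w\otimes j$ is a limit of terms of type $u$. If $S_1=S$, we compress $j$ to a morphism $Z_\tau\to Z_{\tau'}$. This is a scalar if $\tau=\tau'$, and zero if $\tau\not\cong\tau'$.
\end{proof}

We can now state and prove the classification.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{itemize}
\item[(i)] Up to unitary equivalence and parity change, the irreducible admissible representations of $\A$ are in bijection with the triples $(\xi,\lambda,\tau)$ such that:
\begin{itemize}
\item[$\bullet$] $\xi$ is a minimal datum, up to equivalence;
\item[$\bullet$] $\lambda$ is an irreducible supermodule over $\W(S)$ for a finite coloured set $S$, up to isomorphism and parity change;
\item[$\bullet$] $\tau$ is an irreducible representation of the compact group $U_\xi$, up to equivalence;
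\item[$\bullet$] $c(S)+\deg\tau=c(F)$.
\end{itemize}
\item[(ii)] Every primary admissible representation is a multiple of an irreducible one. In particular, the pairs in Example \ref{ex:pairs}(i) are of type I.
\item[(iii)] If $F=\emptyset$, the spherical representations in (i) are those with $S=\emptyset$ and $\tau$ trivial. For these, $H_\emptyset$ is a line, and the spherical function is $w\mapsto\la w\,\xi^m,\xi^m\ra$ for $w\in\W(D^m)\subset\A$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:equiv} and Theorem \ref{thm:data}, we may fix a minimal datum $\xi$ and study the representations of $\C$.

Let $M$ be a nonzero representation. Since $(S,n)=X_S\otimes L^n$ and $L^n$ is finite, we have $M(X_S\otimes Z_\tau)\neq0$ for some $S$ and $\tau$. Choose these with $\#S$ minimal. Then $M$ kills the terms $u$ in Lemma \ref{lem:lowest}. So the endomorphisms of $X_S\otimes Z_\tau$ act on $M(X_S\otimes Z_\tau)$ through the image of the finite dimensional superalgebra $\W(S)$.

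By Lemma \ref{lem:gen}, each irreducible $\W(S)$-submodule of this space generates an irreducible subrepresentation of $M$. Taking orthogonal complements and using Zorn's lemma, we find that $M$ is a direct sum of irreducibles. This proves (ii).

Suppose that $M$ is irreducible. Then $\lambda=M(X_S\otimes Z_\tau)$ is an irreducible $\W(S)$-supermodule, and it generates $M$. By Lemma \ref{lem:lowest}, $M(X_{S'}\otimes Z_{\tau'})=0$ whenever $\#S'=\#S$ and $(c(S'),\tau')\neq(c(S),\tau)$. So $\lambda$ and $\tau$ are invariants of $M$.

The approximations in Lemma \ref{lem:lowest} do not depend on $M$. Hence the $\W(S)$-module $\lambda$ determines the action of all endomorphisms of $X_S\otimes Z_\tau$. By Lemma \ref{lem:gen}, the pair $(\lambda,\tau)$ determines $M$. Also, $M$ is concentrated in degree $c(S)+\deg\tau$, and $\Pi M$ has the invariants $(\Pi\lambda,\tau)$.

It remains to realize every pair. Choose finite dimensional representations $V_b$ of the $\B_b$, and regard $V=(V_b)$ as a polynomial superfunctor supported on sets with one point. Let $M_V$ be the Fock functor of $(\Hc\oplus V,\xi)$. Let $M_{V,S}\subset M_V$ be spanned by the products whose factors from $V$ occupy a set of content $c(S)$. It is a subrepresentation, because the $\xi_i$ do not involve $V$. Lemma \ref{lem:fock} gives
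\begin{equation}\label{eq:value}
M_{V,S}(X_S\otimes Z_\tau)=V^{\otimes S}\otimes\tau,\qquad V^{\otimes S}=\bigotimes_{s\in S}V_{b(s)},
\end{equation}
and $M_{V,S}(X_{S'}\otimes Z)=0$ for $\#S'<\#S$ and $Z$ finite.

Take $V_b=\B_b^{\oplus N}$ with $N\ge\#S$. A product of distinct free generators then generates a free $\W(S)$-submodule of $V^{\otimes S}$. So every $\lambda$ occurs in (\ref{eq:value}) up to parity change, and it generates an irreducible representation with the required invariants. This proves (i).

If $F=\emptyset$, then $H_\emptyset=M(\one)$. This is nonzero exactly when $S=\emptyset$ and $\tau$ is trivial, in which case it is the line $\lambda$. Now (iii) follows from (\ref{eq:phi}). For odd $w$, both sides of the formula vanish.
\end{proof}

If all $\B_b=\CC$, then $\lambda$ is a $d$-tuple of partitions. Each colour with $\B_b=\C(1)$ contributes a strict partition instead \cite{Se}.

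\subsection{Duality with Schur superalgebras}
Write $T(\xi,\lambda,\tau)$ for the irreducible representation with invariants $(\xi,\lambda,\tau)$. We extend this notation additively to all finite dimensional $\W(S)$-supermodules $\lambda$. Put
\[
\mathcal S(V,S)=\End_{\W(S)}(V^{\otimes S}).
\]
When each $\B_b$ is $\CC$ or $\C(1)$, this is a tensor product of the Schur superalgebras $\mathcal S(m|n,k)$ and $\mathcal Q(n,k)$ of \cite[\S3.2]{Ax}. Let $H_V$ be the admissible representation given by the part of $M_V$ of degree $c(F)$.

\begin{theorem}\label{thm:duality}
There is a decomposition
\[
H_V\cong\bigoplus_{c(S)+\deg\tau=c(F)}T(\xi,V^{\otimes S},\tau)\otimes\tau ,
\]
where $S$ runs over isomorphism classes of finite coloured sets. Different summands have no common irreducible constituent. The algebra of intertwiners of a summand is $\mathcal S(V,S)_0\otimes\End(\tau)$.
\end{theorem}

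\begin{proof}
The space $M_{V,S}(S',n)$ is the sum of the spaces $V^{\otimes S_1}\otimes\Sym(\Hc)[S'\setminus S_1]$ over the subsets $S_1\subset S'$ of content $c(S)$. By (\ref{eq:F}), $M_{V,S}$ is therefore generated by the spaces (\ref{eq:value}). Now apply Lemmas \ref{lem:lowest} and \ref{lem:gen}.
\end{proof}

\section{Products of symmetric groups}\label{sec:ex}

\subsection{The parameters}
Let $G=\Si_\infty^d$ with $K$ the diagonal. Thus $q=1$, $F=\emptyset$, $e_1=1$, all $\B_b=\CC$, and $D_1$ has one point of each colour. A minimal datum is supported on the subsets of $D_1$. It consists of Hilbert superspaces $\Hc_C$, for $\emptyset\ne C\subset\{1,\dots,d\}$, and an even unit vector
\begin{equation}\label{eq:d}
\xi\in\bigoplus_\pi\ \bigotimes_{C\in\pi}\Hc_C ,
\end{equation}
where $\pi$ runs over the set partitions of $\{1,\dots,d\}$.

\begin{examples}
(i) For $d=1$ there is a single minimal datum, with $U_\xi=U(1)$. The character $\tau$ is determined by $\lambda$, and we recover Lieberman's classification by partitions.

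(ii) For $d=2$ we have $\xi\in(\Hc_1\otimes\Hc_2)\oplus\Hc_{12}$. The squared Schmidt coefficients of the first component, on even and on odd vectors, are Thoma's parameters $\alpha_j$ and $\beta_j$. The squared norm of the second component is $\gamma$. The group $U_\xi$ is $U(1)\times\prod U(m)$, with one factor $U(m)$ for each value of multiplicity $m$ among the nonzero $\alpha_j$, and likewise for the $\beta_j$. The irreducible representations of $U(m)$ are indexed by pairs of partitions of total length at most $m$. This accounts for the inequalities in Okounkov's theorem.

(iii) For $d=3$ we obtain (\ref{eq:three}). By Theorem \ref{thm:data}, a minimal datum with $\Hc_C\ne0$ for some $\#C\geq2$ gives a spherical function which does not come from any vector in a tensor product of three Hilbert superspaces.

(iv) Take $d=2$, but let $\B_1=\B_2=\C(1)$, with generators $c_1$ and $c_2$, and let $e_1=(1+\sqrt{-1}\,c_1c_2)/2$. Write $\Hc_b=\CC^{1|1}\otimes E_b$ with $E_b$ even. The even vectors of $\CC^{1|1}\otimes\CC^{1|1}$ fixed by $e_1$ form a line, so the first component of $\xi$ is a vector of $E_1\otimes E_2$. The spherical representations are thus indexed by sequences $\alpha_1\ge\alpha_2\ge\dots\ge0$ with sum at most $1$, as are Nazarov's spin characters.
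\end{examples}

\subsection{Limits of tensor products}
The functions in (iii) are nevertheless limits of Neretin's functions.

\begin{corollary}
The spherical function of any irreducible spherical representation of $(\Si_\infty^d,\Si_\infty)$ is a pointwise limit of functions
\[
g\mapsto\la g\,\zeta^{\otimes m},\zeta^{\otimes m}\ra\qquad(g\in\Si_m^d),
\]
where $\zeta$ is an even unit vector in a tensor product $V_1\otimes\dots\otimes V_d$ of finite dimensional Hilbert superspaces.
\end{corollary}

\begin{proof}
Let $\xi$ be as in (\ref{eq:d}). By approximation, we may assume that all $\Hc_C$ are finite dimensional. Put $E_{C,b}=\Hc_C$ if $b=\min C$, and $E_{C,b}=\CC$ for the other $b\in C$. Let $V_b=\bigoplus_{C\ni b}E_{C,b}\otimes\CC^N$. Embed $\Hc_C$ isometrically in $\bigotimes_{b\in C}V_b$ by
\[
y\mapsto y\otimes N^{-1/2}\sum_{k=1}^N v_k^{\otimes C},
\]
where $v_1,\dots,v_N$ is the standard basis of $\CC^N$. Let $\zeta_N$ be the resulting image of $\xi$.

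Expand $\la g\,\zeta_N^{\otimes m},\zeta_N^{\otimes m}\ra$ according to the set partitions chosen in the $2m$ factors. A term vanishes unless $g$ preserves the label $C$ of every point. In that case, join two blocks on opposite sides if $g$ maps a point of the first into the second. A connected component of this graph with $r$ blocks on each side contributes a factor $N^{1-r}$, and the rest of the term does not depend on $N$. As $N\to\infty$, the terms which survive are those in which $g$ maps blocks onto blocks. Their sum is $\la g\,\xi^m,\xi^m\ra$.
\end{proof}

\appendix

\section{Finite objects in symmetric tensor $C^*$-categories}\label{app}

Let $\C$ be an essentially small symmetric tensor $C^*$-category with direct sums and subobjects, and with $\End(\one)=\CC$. We write $s$ for its symmetry. The finite, that is dualizable, objects are closed under sums, tensor products and subobjects. The morphism spaces between them are finite dimensional \cite{LR}.

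A \emph{fibre functor} is a symmetric tensor $*$-functor, with unitary structure maps, to finite dimensional Hilbert superspaces and even maps. We use the following theorem of Doplicher and Roberts \cite{DR}; see also \cite{Mu}.

\begin{theorem}\label{thm:DR}
The category $\C^f$ of finite objects has a fibre functor $\omega$, which is unique up to unitary monoidal isomorphism. The group $\widehat U$ of unitary monoidal automorphisms of $\omega$ is compact, and contains the parity operator in its centre. The functor $\omega$ identifies $\C^f$ with the category of finite dimensional unitary representations of $\widehat U$, graded by this operator.
\end{theorem}

\begin{lemma}\label{lem:finite}
Let $X$ be any object and $Z$ a finite object.
\begin{itemize}
\item[(i)] Every morphism $Z\to X$ factors through a finite subobject of $X$. The finite subobjects of $X$ form a directed set.
\item[(ii)] Every finite subobject of $X\otimes Z$ lies in $Z_1\otimes Z$ for some finite subobject $Z_1\subset X$.
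\item[(iii)] If $t:X\to Y$ is compact, then $tp\to t$ and $p't\to t$ in norm, as $p$ and $p'$ run over the projections onto finite subobjects of $X$ and $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
For $f:Z\to X$, the element $f^*f$ has finite spectrum. So $f$ has a polar decomposition, and its range is isomorphic to a subobject of $Z$. Applying this to a direct sum of two finite subobjects shows directedness. For (ii), a morphism $Z'\to X\otimes Z$ corresponds to a morphism $Z'\otimes\bar Z\to X$, to which (i) applies. Part (iii) follows from (i) for morphisms which factor through a finite object, and hence for their limits.
\end{proof}

For $\eta:\one\to X\otimes W$ and $\zeta:\one\to Y\otimes W$, define their \emph{contraction} along $W$ by
\begin{equation}\label{eq:contr}
[\eta,\zeta]=(1_X\otimes\zeta^*s_{W,Y})(\eta\otimes1_Y):Y\to X .
\end{equation}
We have $[\eta,\zeta]^*=[\zeta,\eta]$, $[(f\otimes1)\eta,\zeta]=f[\eta,\zeta]$ and $\|[\eta,\zeta]\|\le\|\eta\|\,\|\zeta\|$.

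\begin{proposition}\label{prop:compact}
Every contraction $[\eta,\zeta]$ is compact.
\end{proposition}

\begin{proof}
Consider the self-adjoint morphisms
\[
A=[\eta,\eta]\in\End(X),\qquad A'=[s\eta,s\eta]\in\End(W).
\]
Naturality of the symmetry gives $(A\otimes1)\eta=(1\otimes A')\eta$. Hence
\begin{equation}\label{eq:transfer}
(f(A)\otimes1)\eta=(1\otimes f(A'))\eta
\end{equation}
for every continuous real function $f$. If $f(A)=0$, it follows that $f(A')A'=0$, and similarly with $A$ and $A'$ exchanged. So $A$ and $A'$ have the same nonzero spectrum.

Let $x_1,\dots,x_k$ be distinct points of this spectrum with $|x_j|\ge\epsilon>0$. Choose continuous functions $f_j$ with values in $[0,1]$, with disjoint supports, and with $f_j(x_j)=1$. The vectors $\eta_j=(f_j(A)\otimes1)\eta$ are orthogonal, and $\sum_j\|\eta_j\|^2\le\|\eta\|^2$. On the other hand,
\[
\epsilon\le\|f_j(A)A\|=\|[\eta_j,\eta]\|\le\|\eta_j\|\,\|\eta\| .
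\]
So $k\le\|\eta\|^4/\epsilon^2$, and the spectrum can accumulate only at $0$.

The spectral projections $p$ of $A$ and $p'$ of $A'$ for the set $\{|x|\ge\epsilon\}$ therefore belong to $\C$. Let $Z$ and $Z'$ be their images. By (\ref{eq:transfer}), $R=(p\otimes1)\eta$ is a morphism $\one\to Z\otimes Z'$. Define
\[
E=R^*s_{Z',Z}(1\otimes A^{-1}):Z'\otimes Z\to\one,
\]
where the inverse is taken on $Z$. Then $(1\otimes E)(R\otimes1)=AA^{-1}=1_Z$. Using (\ref{eq:transfer}) again, $(E\otimes1)(1\otimes R)=A'^{-1}A'=1_{Z'}$. Thus $Z$ is finite.

Next we prove the estimate
\begin{equation}\label{eq:est}
\|[\eta,\zeta]\|^2\le\|A\|\,\|\zeta\|^2 .
\end{equation}
We may assume that $\|\zeta\|=1$. For $1\le j\le N$, let $u_j:W^{\otimes(N-1)}\to X\otimes W^{\otimes N}$ insert $\eta$, with its factor $W$ in position $j$. Then $\|u_j^*u_j\|\le\|\eta\|^2$. For $j\ne l$, the morphism $u_j^*u_l$ is $A'$ on one factor, composed with permutations. Hence
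\[
\Big\|\sum_ju_ju_j^*\Big\|=\big\|(u_j^*u_l)_{j,l}\big\|\le\|\eta\|^2+(N-1)\|A'\| .
\]
Tensor $\sum_ju_ju_j^*$ with the identity of $Y^{\otimes N}$, and compress it by the isometry $1_X\otimes\zeta^{\otimes N}$. Each summand becomes $[\eta,\zeta][\eta,\zeta]^*$. So $N\|[\eta,\zeta]\|^2$ satisfies the same bound. Letting $N\to\infty$ and using $\|A'\|=\|A\|$ gives (\ref{eq:est}).

Finally, apply (\ref{eq:est}) to $((1-p)\otimes1)\eta$ in place of $\eta$. Its self-contraction is $(1-p)A$, which has norm at most $\epsilon$. Therefore $\|(1-p)[\eta,\zeta]\|^2\le\epsilon\|\zeta\|^2$. Since $p[\eta,\zeta]$ factors through $Z$ and $\epsilon$ is arbitrary, the proposition follows.
\end{proof}

The last lemma is standard. It is the unitary counterpart of evaluation at one object, as in \cite[Proposition A.1]{Ax}.

\begin{lemma}\label{lem:gen}
Let $M$ and $M'$ be representations of a $*$-supercategory, and let $X$ be an object. Let $N\subset M(X)$ and $N'\subset M'(X)$ be subrepresentations of $\End(X)$, and let $\la N\ra$ and $\la N'\ra$ be the subfunctors they generate. Then $\la N\ra(X)=N$, and evaluation at $X$ is a bijection from the intertwiners $\la N\ra\to\la N'\ra$ to the intertwiners $N\to N'$. In particular, $\la N\ra$ is irreducible if and only if $N$ is.
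\end{lemma}

\begin{proof}
The first claim is clear, and so is injectivity. For $f,g:X\to Y$ and $v,w\in N$, we have $\la fv,gw\ra=\la g^*fv,w\ra$. So every unitary intertwiner of $N$ extends to $\la N\ra$. Apply this to $N\oplus N'$, whose algebra of intertwiners is spanned by unitaries.
\end{proof}

\end{document}
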